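\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\cone}{{\mathcal C}}
\newcommand{\w}{{\omega}}
\newcommand{\ind}{{\rm ind}}
\begin{document}

\title{Deformations of symplectic projective bundles and periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For certain projective bundles over an abelian
surface, the cone of classes reached by deforming a K\"ahler form
through symplectic forms is bounded by a quadric, on which the volume
is positive and no Gromov--Witten class has zero area. The obstruction
comes from periodic orbits of non-Hamiltonian flows. It applies to
every projective bundle over a torus, and shows that the standard
forms on such a bundle never deform to a monotone one. \end{abstract}

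\maketitle

\section*{\bf Introduction}

A symplectic form on a closed manifold $X$ of dimension $2n$ can always
be deformed so as to move its cohomology class a little, and one may
try to keep on moving it. I will call the set of classes which can be
reached from a given form, along paths of symplectic forms, its
deformation cone. Two things are known to bring such a path to an end.
The volume $a^{n}$ of the class $a$ has to stay positive, and so does
the area of each nonzero homology class which carries a Gromov--Witten
invariant, in $X$ or in a finite cover. The problem considered here is
whether, in dimension six and above, anything else can.

In dimension four the second condition was brought out by McDuff [18].
The two conditions describe the symplectic cone when $b^{+} = 1$ [15],
and they account for the other computations in [6, 7, 12]; see the
survey [14]. Much less is known in higher dimensions, even for
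projective bundles [cf.\ 16, 17]. In the published computations known
to me, the part of the boundary where the volume is positive is made
of pieces of hyperplanes.

I show that there is a third obstruction, in every even dimension at
least six. The first section describes the manifolds and states the
results. The second proves that the obstruction exists, using Floer
homology. The third shows that for a family of projective manifolds it
is the whole answer, so that their deformation cones are bounded by a
quadric. This rules out a natural way of looking for a non-K\"ahler
monotone six-manifold [3]. Whether such a manifold exists is not
decided here; an appendix lists this and some related questions.

\section*{\bf \S 1 The deformation cone of a projective bundle}

Let $T = V/\Lambda$ be an oriented torus of dimension $2m > 0$. Its
cohomology classes will be identified with constant forms. Let $E$ be
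a complex vector bundle of rank $r \geq 2$ over $T$, let
$$\pi : X = \PP(E) \rightarrow T$$ be its projective bundle, and let
$c$ be the first Chern class of the tangent bundle along the fibers.
Every class in $H^{2}(X;\R)$ is uniquely of the form $\alpha + fc$,
with $\alpha \in H^{2}(T;\R)$ and $f \in \R$.

A $PU(r)$-connection $A$ on a projective bundle has a coupling form
$\Sigma_{A}$ [9], which is a closed two-form in the class $c$. The
vertical and horizontal spaces are orthogonal for $\Sigma_{A}$. Its
vertical part $\sigma$ is the Fubini--Study form giving a line area
$r$, and its horizontal part $\kappa$ is the curvature of $A$ paired
with the moment map. If $\alpha^{m} > 0$, then
$$\pi^{*}\alpha + f\Sigma_{A}$$ is symplectic for small $f > 0$, with
first Chern class $c$. I will call these forms standard. They are all
deformation equivalent, since the space of pairs $(\alpha,A)$ is
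connected, and I write $\cone(X)$ for their deformation cone. When $T$
is an abelian variety and $E$ is holomorphic, there are K\"ahler forms
among them.

Holomorphic spheres show that $f > 0$ on $\cone(X)$. A standard form
with $f$ small tames an almost-complex structure which is the usual
one on the fibers, and for which $\pi$ is holomorphic. All holomorphic
spheres then lie in fibers, and the lines are regular. If $\zeta$ is
the hyperplane class, the invariant counting lines which meet a point
and cycles dual to $\zeta^{r-1}$ and $\zeta$ is therefore one. It
keeps this value along a deformation for as long as $f > 0$ [19]. If
$f$ reached zero, a compact family of compatible almost-complex
structures would have nonconstant spheres of arbitrarily small area,
which is impossible.

Here is the example to keep in mind; it uses a pair of symplectic
forms on the four-torus, in the manner of [11]. Let $m = 2$ and
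$$E = L \oplus L^{-1} \oplus \C^{r-2} \;,$$ and give the line bundle
$L$ a connection whose Chern form is the constant form $l = c_{1}(L)$.
Then $\kappa = \mu\, l$, where $\mu$ is a Hamiltonian of mean zero for
a circle action on the fibers. The horizontal part of
$\pi^{*}\alpha + f\Sigma_{A}$ is $\alpha + f\mu\, l$. This form is
therefore symplectic for {\bf every} $f > 0$, provided that
$$\alpha^{2} > 0 \;, \qquad (\alpha \cdot l)^{2} < \alpha^{2}\, l^{2}
\;. \leqno(1)$$ When $\alpha$ degenerates, it degenerates along the
hypersurface $\mu = 0$, although its volume stays positive. One might
expect a less symmetrical form to avoid this. Notice, however, that on
that hypersurface the symplectic vector field dual to
$\pi^{*}\iota_{\gamma}\alpha$, $\gamma \in \Lambda$, projects to the
constant field $\gamma$, however small $\alpha$ may be.

The main step below is to show that this motion cannot be deformed
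away. For every form in the deformation class, and every
$\gamma \in r\Lambda$, the field dual to $\pi^{*}\iota_{\gamma}\alpha$
has an orbit of period one in the class $\gamma$. It follows that
$$\cone(X) \subset \{\, \alpha + fc \;|\; f > 0,\ \alpha^{m} > 0 \,\}$$
for every $E$ (Theorem 2.5). In the example equality holds, as soon as
$l^{2} > 0$ (Theorem 3.2).

The method has several antecedents. Floer theory was used to control
flux by Ono [20], and Seidel [23] made Floer-theoretic analogues of
flux into invariants of closed manifolds. Lee [13] obtained
noncontractible orbits from Gromov invariants. Changes of the
symplectic form in Floer theory are studied in [1, 8], and keeping one
equation while the form varies is a device usually credited to Fukaya.
The spectral sequence in 2.4 is of the kind considered in [10].

\section*{\bf \S 2 Floer homology along a deformation}

\noindent
{\bf 2.1} Fix $\gamma \in r\Lambda$. Let $\tau$ be the coordinate on
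$S^{1} = \R/\Z$, put $Y = X \times S^{1}$ and $\xi = \ker d\tau$, and
define $$p : Y \rightarrow T \;, \qquad p(x,\tau) = \pi(x) - \tau\gamma
\;.$$ The map $(p,\tau) : Y \rightarrow T \times S^{1}$ is the
projective bundle of the pullback $E'$ of $E$ by
$(y,\tau) \mapsto y + \tau\gamma$.

A closed two-form $\Omega$ on $Y$ is {\bf admissible} if it is
nondegenerate on $\xi$, if $c_{1}(\xi,\Omega) = c$, and if
$$[\Omega] = p^{*}\alpha + fc$$ for some $\alpha \in H^{2}(T;\R)$ and
some $f > 0$. No condition is put on $\alpha$. The kernel of $\Omega$
is spanned by a vector field $R_{\Omega}$ with
$d\tau(R_{\Omega}) = 1$.

Let $\LL$ be the space of sections $x$ of $\tau : Y \rightarrow S^{1}$
for which the loop $\bar x = p \circ x$ is contractible. An {\bf orbit}
of $\Omega$ is an element of $\LL$ with $\dot x = R_{\Omega}$. Call
$\Omega$ {\bf generic} if the linearized return map of no orbit has
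eigenvalue one; the orbits are then finitely many disjoint circles.
Write $\|\cdot\|$ for the $L^{2}$-norm. By the Arzel\`a--Ascoli
theorem, for any open set $U$ containing all the orbits there is a
$\delta > 0$ such that
$$\|\dot x - R_{\Omega}\| \geq \delta \quad \mbox{for all } x \in \LL
\mbox{ not contained in } U \;. \leqno(2)$$

Let $R$ be a vector field with $d\tau(R) = 1$, and $J$ a complex
structure on $\xi$. A trajectory of $(R,J)$ is a path
$s \mapsto u(s,\cdot)$ in $\LL$ which solves
$$\partial_{s}u + J(\partial_{\tau}u - R) = 0 \leqno(3)$$ and
converges at both ends to integral curves of $R$. The pair is regular
if the linearized equation is surjective along every trajectory.

Suppose that $\Omega$ is generic. Two paths $u, u'$ in $\LL$ between
the same two orbits fit together to a torus $w$, and their Fredholm
indices differ by $2c(w)$. The map $p \circ w$ is contractible on one
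of the two circles, so $p^{*}\alpha$ vanishes on $w$. Thus
$$\int u^{*}\Omega - \frac{f}{2}\, \ind\, u \quad \mbox{depends only on
the ends of } u \;. \leqno(4)$$ Moreover $\pi_{2}(Y)$ is generated by a
line in a fiber, so a sphere of positive area has Chern number at
least two. The formation of a bubble therefore lowers the index by at
least four.

This is the monotone case of Floer's theory [4, 5, 21], in its version
for mapping tori [2]; the flow of $R_{\Omega}$ identifies $(Y,\Omega)$
with the mapping torus of its return map. Choose $J$ compatible with
$\Omega$ so that $(R_{\Omega},J)$ is regular. There are finitely many
trajectories of index one, up to translation in $s$. Let $\tilde Y$ be
the pullback of the covering $V \rightarrow T$ by $p$, and form the
$\Z/2$-vector space of {\bf finite} sums of lifts of orbits to
$\tilde Y$. Counting lifts of trajectories of index one defines a
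differential on this space. Let $HF(\Omega)$ be its (ungraded)
homology.

By the usual continuation argument, $HF(\Omega)$ is independent of
$J$, and is unchanged when a term $dK \wedge d\tau$ is added to
$\Omega$. Since such a term can be chosen to make the form generic,
$HF(\Omega)$ is defined up to isomorphism for every admissible form.
It vanishes if $\Omega$ has no orbits.

It is also constant along any segment
$\Omega^{\rho} = \Omega + \rho\, d\beta$ of admissible forms. Indeed,
let $\psi_{\rho}$ be the flow of the field $W_{\rho}$, tangent to
$\xi$, for which $\iota_{W_{\rho}}\Omega^{\rho} + \beta$ vanishes on
$\xi$. This one-form is a multiple of $d\tau$, so
$\psi_{\rho}^{*}\Omega^{\rho} = \Omega + dK_{\rho} \wedge d\tau$ for
suitable functions $K_{\rho}$.

To go further we need equations whose vector field is not exactly
$R_{\Omega}$. Say that $(R,J)$ is {\bf subordinate} to the generic
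form $\Omega$ if there are an open set $U$ containing the orbits, and
an $\epsilon > 0$, such that \medskip

\noindent i) $\Omega$ tames $J$, while on $U$ it is compatible with
$J$ and $R = R_{\Omega}$; and \medskip

\noindent ii) for every $R'$ on the segment from $R$ to $R_{\Omega}$
and every $x \in \LL$, the field $v = -J(\dot x - R')$ along $x$
satisfies $$\int_{S^{1}} \Omega(v,\dot x)\, d\tau \geq \epsilon
\|v\|^{2} \;,$$ and $\|v\| \geq \epsilon$ unless $x$ is contained in
$U$. \medskip

\noindent Since $\dot x = R' + Jv$, the integrand here is
$$\Omega(v,\dot x) = \Omega(v,Jv) + \Omega(v,R') \;, \leqno(5)$$ and
the last term vanishes on $U$. \bigskip

\noindent {\bf 2.2 Proposition} {\it If $(R,J)$ is regular and
subordinate to $\Omega$, then its trajectories of index one define a
complex with homology $HF(\Omega)$.} \medskip

\noindent {\it Proof:} Choose a compatible $J'$ with $(R_{\Omega},J')$
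regular. Join $(R,J)$ to $(R_{\Omega},J)$ by the segment, and then to
$(R_{\Omega},J')$ through tame structures which are compatible on $U$.
After decreasing $\epsilon$, the inequalities of ii) hold along the
whole path; on its second part they follow from (2) and (5).

They also survive a $C^{0}$-small change of the complex structures.
A change of size $\eta$ alters the integral of the first term of (5)
by $O(\eta)\|v\|^{2}$. It alters that of the second term by zero if
$x$ lies in $U$, and otherwise by
$O(\eta)\|v\| \leq O(\eta)\|v\|^{2}/\epsilon$.

Now let the pair in (3) depend on $s$ in any way, with values in this
slightly thickened path. Then $\partial_{s}u$ is the field $v$ of ii),
so every solution satisfies
$$\epsilon \int\!\!\int |\partial_{s}u|^{2}\, ds\, d\tau \leq
\int u^{*}\Omega \;.$$ By (4), solutions of a given index have bounded
energy.

This bound is the only use which Floer's construction makes of the
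Hamiltonian character of the vector field away from the orbits. The
elliptic estimates and Gromov compactness need only the bound and the
taming condition. By ii) all our vector fields have the same integral
curves in $\LL$, and near these (3) is Floer's equation for $\Omega$.
Exponential decay, the Fredholm theory and gluing are therefore
unchanged. The continuation equations, and the homotopies between
them, are made regular as usual by a small perturbation of the
$s$-dependent complex structure. Only solutions of index at most two
are needed, so no bubbles occur.

Thus $(R,J)$ defines a complex. Running through the path in the two
directions gives chain maps to and from the complex of
$(R_{\Omega},J')$, whose composites are homotopic to the identity. All
the counts are finite in $Y$, so these maps and homotopies preserve
finite sums in $\tilde Y$. \bigskip

\noindent {\bf 2.3 Proposition} {\it The isomorphism class of
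$HF(\Omega_{t})$ is constant along a smooth path $\Omega_{t}$ of
admissible forms.} \medskip

\noindent {\it Proof:} It is enough to prove this near $t = 0$. By
adding one term $dK \wedge d\tau$ to all the forms, we may suppose
that $\Omega_{0}$ is generic. Put $R = R_{\Omega_{0}}$, choose a
compatible $J$ with $(R,J)$ regular, and use the metric
$\Omega_{0}(\cdot,J\cdot)$ on $\xi$.

A tubular neighborhood of the orbits retracts to a union of circles.
On it we can therefore write $\Omega_{t} - \Omega_{0} = d\lambda_{t}$,
with $\lambda_{t} \rightarrow 0$ smoothly as $t \rightarrow 0$. Let
$\chi$ be a cutoff function supported in this neighborhood, equal to
one on an open set $U$ containing the orbits, and put
$$\Omega' = \Omega_{t} - d(\chi\lambda_{t}) \;.$$ For small $t$ the
segment from $\Omega_{t}$ to $\Omega'$ is admissible, so
$HF(\Omega_{t}) \cong HF(\Omega')$ by 2.1.

The form $\Omega'$ equals $\Omega_{0}$ on $U$, and converges to
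$\Omega_{0}$ as $t \rightarrow 0$. Let $\delta$ be the constant in (2)
for $\Omega_{0}$ and $U$, let $R'$ lie between $R$ and $R_{\Omega'}$,
and let $t$ be small. Then $\|v\| \geq \delta/2$ for every loop not
contained in $U$. In particular $\Omega'$ has the same orbits as
$\Omega_{0}$, and is generic. We may also suppose that
$$\Omega'(v,Jv) \geq \frac{1}{2}|v|^{2} \;, \qquad
|\Omega'(v,R')| = |\Omega'(v,R' - R_{\Omega'})| \leq
\frac{\delta}{8}|v| \;.$$ The second expression vanishes for a loop in
$U$, and for any other loop its integral is at most $\|v\|^{2}/4$.
Hence $(R,J)$ is subordinate to $\Omega'$. Its complex, which defines
$HF(\Omega_{0})$, computes $HF(\Omega')$ as well. \bigskip

\noindent {\bf 2.4 Proposition} {\it Let $\alpha^{m} > 0$, and let $A$
be a connection on $Y \rightarrow T \times S^{1}$. For small $f > 0$,
$$HF(p^{*}\alpha + f\Sigma_{A}) \cong (\Z/2)^{r} \;.$$}

\noindent {\it Proof:} By 2.3 we may choose $\alpha$ and $A$ as we
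like, and then take $f$ as small as we like. We will construct a
regular pair whose equation projects to the base, show that it is
subordinate, and compute its homology. \medskip

\noindent {\it The base.} Choose oriented coordinates $y_{i}$ in which
$\Lambda = \Z^{2m}$, and let $\alpha$ and $J_{T}$ be the standard
symplectic and complex structures. Put
$$h = \eta \sum_{i} \cos 2\pi y_{i} \;, \qquad X_{h} = J_{T}\nabla h
\;,$$ with $\eta > 0$ so small that the Hessian of $h$ has norm at
most one. The field $\partial_{\tau} + X_{h}$ spans the kernel of
$\alpha - dh \wedge d\tau$.

We use the following facts [cf.\ 22]. The contractible orbits of
$X_{h}$ of period one are the critical points of $h$, and they are
nondegenerate. The solutions of
$$\partial_{s}\bar u + J_{T}\partial_{\tau}\bar u + \nabla h(\bar u)
= 0 \leqno(6)$$ which join them are the downward gradient lines of
$h$, and these are regular. The first statement follows from
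Wirtinger's inequality. For the second, Fourier series show that
$$\|\partial_{s}\phi + J_{T}\partial_{\tau}\phi\| \geq 2\pi\|\phi\|$$
for $\phi \in W^{1,2}(\R \times S^{1},V)$ with mean zero on each
circle. Applied to $\phi = \partial_{\tau}\bar u$, this gives
$\partial_{\tau}\bar u = 0$. It also shows that the linearized
operator is invertible on functions of mean zero. On functions of $s$
alone that operator is surjective, because the gradient flow, a
product of flows on circles, is Morse--Smale.

Let $G \subset T$ be the graph consisting of the points with at most
one coordinate outside $\frac{1}{2}\Z$. It is the union of the
critical points and the gradient lines along which the Morse index
drops by one. All other gradient lines are disjoint from $G$. \medskip

\noindent {\it The pair.} We have
$c_{1}(E') = c_{1}(E) + d\tau \wedge \iota_{\gamma}c_{1}(E)$. Since
$\gamma \in r\Lambda$, this class is divisible by $r$ on the
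two-complex $G \times S^{1}$. Hence $Y$ is a trivial projective bundle
over $O \times S^{1}$, for some neighborhood $O$ of $G$. Choose $A$ to
be flat there, and trivial in the directions of $O$, with
$\partial_{\tau}$ lifting to $\partial_{\tau} + X_{0}$. Here $X_{0}$
is a fixed infinitesimal rotation of $\C P_{r-1}$, whose time-one map
is a diagonal unitary matrix with distinct eigenvalues. Let
$B \subset O$ be a union of small open balls about the critical
points, with disjoint closures.

Let $R$ be the horizontal lift of $\partial_{\tau} + X_{h}$. It has
exactly $r$ integral curves in $\LL$ over each critical point, and no
others. They are all nondegenerate.

The connection splits $\xi$ as the sum of the vertical bundle and a
copy of $V$; write $v = (v',\bar v)$ accordingly. We take
$$J(v',\bar v) = (J'v' + N\bar v,\; J_{T}\bar v) \;,$$ where $J'$ is
compatible with $\sigma$ and $J'N + NJ_{T} = 0$. We require that $N$
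vanish over $G \cup \overline{B}$. Over a neighborhood of this set we
require that $J'$ depend only on $\tau$ and the point of
$\C P_{r-1}$, and that it be regular for the Floer equation of
$X_{0}$. If $u$ is a trajectory of $(R,J)$, then $\bar u = p \circ u$
solves (6). The linearized operator at $u$ is triangular, and its
horizontal block is surjective.

A trajectory over $G$ is a pair, consisting of a possibly constant
gradient line and a Floer trajectory of $X_{0}$. It is therefore
regular. For any other trajectory, the map
$(s,\tau) \mapsto (\bar u(s),\tau)$ is an embedding, and
$\bar u(s) \notin G \cup \overline{B}$ for an interval of values of
$s$. Since $\partial_{s}\bar u \neq 0$, variations of $N$ add arbitrary
vertical terms to (3) over that interval. By unique continuation these
span the cokernel of the vertical block. The Sard--Smale theorem now
provides an $N$ for which $(R,J)$ is regular. Fix it, and note that
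$(R,J)$ does not depend on $f$. \medskip

\noindent {\it Subordination.} Consider
$$\Omega = p^{*}\alpha - d(h \circ p) \wedge d\tau + f\Sigma_{A} \;,$$
which has the same Floer homology as the form in the statement. Put
$U = p^{-1}(B)$ and $|v'|^{2} = \sigma(v',J'v')$. For small $f$,
$$\Omega(v,Jv) = |\bar v|^{2} + f|v'|^{2} + f\sigma(v',N\bar v) +
f\kappa(\bar v,J_{T}\bar v) \geq \frac{1}{2}\left(|\bar v|^{2} +
f|v'|^{2}\right) \;.$$ Also $\iota_{R}\Omega = f\iota_{R}\kappa$. It
follows that $R_{\Omega}$ is horizontal, that $R_{\Omega} - R = O(f)$,
and that $R_{\Omega} = R$ on $U$, where $\kappa$ vanishes. Since $N$
vanishes there too, i) holds.

Let $R'$ lie between $R$ and $R_{\Omega}$. Then
$|\Omega(v,R')| \leq Cf|\bar v|$, with $C$ independent of $f$. The
analogue of (2) in the base gives a $\delta > 0$, also independent of
$f$, such that $\|\dot{\bar x} - X_{h}\| \geq \delta$ for every
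contractible loop $\bar x$ not contained in $B$. Since
$$\bar v = -J_{T}(\dot{\bar x} - X_{h}) + O(f) \;,$$ we have
$\|\bar v\| \geq \delta/2$ whenever $x$ leaves $U$ and $f$ is small.
In that case
$$\int_{S^{1}} |\Omega(v,R')|\, d\tau \leq \frac{2Cf}{\delta}
\|\bar v\|^{2} \leq \frac{1}{4}\|\bar v\|^{2} \;.$$ So the orbits of
$\Omega$ are those of $R$, the form $\Omega$ is generic, and by (5)
the pair $(R,J)$ is subordinate to it. \medskip

\noindent {\it The complex.} The generators in $\tilde Y$ are pairs,
consisting of a critical point of $h$ in $V$ and one of the $r$ fixed
points in $\C P_{r-1}$. Filter them by the Morse index of the critical
point. Trajectories project to gradient lines, so
$$\partial = \partial_{0} + \partial_{1} + \dots + \partial_{2m} \;,$$
where $\partial_{j}$ lowers the Morse index by $j$. The terms
$\partial_{0}$ and $\partial_{1}$ count trajectories over $G$.

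The linearized return maps at the $r$ fixed points are complex linear,
so all Floer trajectories of $X_{0}$ have even index. Thus
$\partial_{0} = 0$. A trajectory counted by $\partial_{1}$ has a fiber
component of index zero, which is constant by regularity. So
$\partial_{1}$ is the sum of $r$ copies of the Morse differential of
$h$ on $V$. With finite sums, this Morse complex is the cellular chain
complex of the tiling of $\R^{2m}$ by cubes, and its homology is
$\Z/2$ in degree zero. The $E^{2}$-term of our finite filtration is
therefore $(\Z/2)^{r}$, in a single filtration degree. The proposition
now follows from 2.2. \bigskip

\noindent {\bf 2.5 Theorem} {\it Let $\w$ be a symplectic form on
$X = \PP(E)$ which is deformation equivalent to a standard one, and
let $[\w] = \alpha + fc$. For every $\gamma \in r\Lambda$, the vector
field $Z$ defined by $$\iota_{Z}\w = \pi^{*}\iota_{\gamma}\alpha$$ has
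an orbit of period one whose projection to $T$ is in the class
$\gamma$. Moreover $f > 0$ and $\alpha^{m} > 0$.} \medskip

\noindent {\it Proof:} Join a standard form $\w_{0}$, with $f_{0}$
small, to $\w_{1} = \w$ by a smooth path of symplectic forms $\w_{t}$
in the classes $\alpha_{t} + f_{t}c$. We saw in \S 1 that
$f_{t} > 0$. Since
$$p^{*}\alpha_{t} = \pi^{*}\alpha_{t} + \pi^{*}\iota_{\gamma}\alpha_{t}
\wedge d\tau \;,$$ the forms
$$\Omega_{t} = \w_{t} + \pi^{*}\iota_{\gamma}\alpha_{t} \wedge d\tau$$
are admissible. The first of them is of the kind considered in 2.4,
with the connection pulled back from $X$. By 2.3,
$HF(\Omega_{1}) \neq 0$, so $\Omega_{1}$ has an orbit. But
$R_{\Omega_{1}} = \partial_{\tau} + Z$, and the graph of a loop in $X$
lies in $\LL$ exactly when the loop projects to the class $\gamma$.
This proves the first assertion.

Integrating $d\pi(Z)$ along the orbit gives $\gamma$. Hence
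$$|\gamma| \leq C\,|\iota_{\gamma}\alpha| \;, \leqno(7)$$ where $C$ is
the maximum over $X$ of the norm of
$d\pi \circ \w^{-1} \circ \pi^{*} : V^{*} \rightarrow V$. This
constant does not depend on $\gamma$. Both sides of (7) are
homogeneous and continuous in $\gamma$, so the inequality extends from
$r\Lambda$ to all of $V$, and $\alpha$ is nondegenerate. The same
applies to each $\alpha_{t}$, so $\alpha_{t}^{m}$ cannot change sign.
\bigskip

\section*{\bf \S 3 A quadric wall}

From now on $T$ has dimension four, and
$E = L \oplus L^{-1} \oplus \C^{r-2}$ with $c_{1}(L)^{2} = 2k > 0$.
There is a complex structure on $T$ for which $L$ is ample, so $X$ is
a projective manifold, of complex dimension $r + 1 \geq 3$. To fill
out its deformation cone we use the fact that $E$ splits in many ways.
\bigskip

\noindent {\bf 3.1 Lemma} {\it If $\alpha^{2} > 0$, there are integral
classes $l$ with $l^{2} = 2k$ for which $|\alpha \cdot l|$ is
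arbitrarily small.} \medskip

\noindent {\it Proof:} For an oriented basis $e_{1},\dots,e_{4}$ of
$\Lambda$, write $e^{ij}$ for the products of the dual basis, and
$\alpha_{ij} = \alpha(e_{i},e_{j})$. If $\alpha$ is a multiple of a
rational form, then in a suitable basis it is a combination of
$e^{12}$ and $e^{34}$, and $l = e^{13} - ke^{24}$ is orthogonal to it.

Otherwise, take the smallest rational subspace of forms whose real
span contains $\alpha$. It has a basis $a_{1},\dots,a_{d}$ with
$d \geq 2$ and $a_{1}$ nondegenerate, and by minimality the
coordinates of $\alpha$ in this basis are independent over $\Q$. Some
primitive vector $e_{1} \in \Lambda$ is not an eigenvector of
$a_{1}^{-1}a_{2}$. The group $\alpha(e_{1},\Lambda)$ then has rank at
least two, so we can complete $e_{1}$ to an oriented basis in which
$\alpha_{13}$ and $\alpha_{14}$ are independent over $\Q$. For any
integers $i$ and $j$, the class
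$$l = e^{12} + ke^{34} + ie^{23} + je^{24}$$ has square $2k$, and the
numbers $\alpha \cdot l = \alpha_{34} + k\alpha_{12} + i\alpha_{14} -
j\alpha_{13}$ are dense in $\R$. \bigskip

\noindent {\bf 3.2 Theorem} {\it The deformation cone of $X$ is
$$\cone(X) = \{\, \alpha + fc \;|\; f > 0,\ \alpha^{2} > 0 \,\} \;.$$}

\noindent {\it Proof:} One inclusion is 2.5. Conversely, given
$\alpha$ with $\alpha^{2} > 0$, the lemma provides a class $l$ of
square $2k$ which satisfies (1). Let $L'$ be the corresponding line
bundle. An $SU(r)$-bundle over a closed oriented four-manifold is
determined by its second Chern number, which is $-2k$ both for $E$ and
for $L' \oplus L'^{-1} \oplus \C^{r-2}$. These bundles are therefore
isomorphic. The example in \S 1 now gives a connection $A$ on $X$ for
which $\pi^{*}\alpha + f\Sigma_{A}$ is symplectic for all $f > 0$, and
decreasing $f$ deforms any of these forms to a standard one. \bigskip

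\noindent {\bf 3.3 Corollary} {\it Let $a = \alpha + fc$, with $f > 0$
and $\alpha^{2} = 0$. Then $a$ is in the closure of $\cone(X)$ but not
in $\cone(X)$. It has positive volume, and it is positive on every
nonzero class which carries a Gromov--Witten invariant, of any genus,
in $X$ or in a finite cover.} \medskip

\noindent {\it Proof:} The first statement follows from the theorem.
The fiber integrals of $\zeta^{r-1}$, $\zeta^{r}$ and $\zeta^{r+1}$
are $1$, $0$ and $2k$, and $c = r\zeta$, so
$$(\alpha + fc)^{r+1} = (rf)^{r-1}\left( \binom{r+1}{2}\alpha^{2} +
2k\,r^{2}f^{2} \right) \;.$$ This is positive when $\alpha^{2} = 0$.

A nonzero class $D$ which carries a Gromov--Witten invariant has
positive area for every element of $\cone(X)$. By the theorem we may
replace $\alpha$ in such an element by any nonzero real multiple of
itself. Hence $\pi_{*}D$ is annihilated by every class of positive
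square, and so vanishes. Thus $D$ is a positive multiple of a line in
a fiber, and $a(D) > 0$. A connected finite cover of $X$ is a bundle
of the same kind over another torus, and the same argument applies to
it. \bigskip

The class $c = c_{1}(X)$ is one of those in the corollary. Thus $X$
has symplectic forms whose classes are arbitrarily close to its first
Chern class, and neither volume nor Gromov--Witten invariants prevent
us from reaching it. For $r = 2$ this would give a monotone
six-manifold with fundamental group $\Z^{4}$, which could not be a
Fano threefold. Theorem 2.5 excludes this, and more generally it shows
that {\it no standard form on a projective bundle over a torus of any
positive dimension deforms to a monotone form.} \bigskip

\noindent
{\bf Appendix: what is left open} \bigskip

\noindent
{\bf 1} The arguments above concern one deformation class. They do not
show that a class with $\alpha^{2} \leq 0$ contains no symplectic form
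at all. A monotone form on $X$ with $r = 2$, necessarily in another
deformation class, would settle the question about six-manifolds
raised in [3]. \bigskip

\noindent
{\bf 2} The example in \S 1 can be repeated over a K3 surface, with two
forms of a hyperk\"ahler triple in place of $\alpha$ and $l$. The
first Chern class again lies in the closure of the deformation cone.
Our proof needs closed one-forms, and says nothing about this simply
connected case. Is the wall still there? \bigskip

\noindent
{\bf 3} For an $SU(r)$-bundle over the four-torus with $c_{2} > 0$,
positivity of the volume is a stronger condition than
$\alpha^{2} > 0$. I do not know whether, together with $f > 0$, it
describes the deformation cone.

\end{document}
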